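\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\KF}{K_{\mathcal{F}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Degree and number of algebraic solutions]{The degree and the number of algebraic solutions\\ of polynomial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible algebraic curve of geometric genus $g$, invariant by a plane foliation of general type and degree $d$, has degree at most $c\,(d-1)\max(g,1)$, where $c$ is an absolute constant. The foliation need not have a first integral and its singularities are arbitrary. This solves the Poincar\'e problem with prescribed genus for foliations of general type. The bound is sharp up to the value of $c$.

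We also prove that an equation $F(x,y,\dot y)=0$ of degree $n$ in $(y,\dot y)$ has either infinitely many rational solutions or at most $c\,n^2$, whatever its degree in $x$. An equation $Q(x,y)\dot y=P(x,y)$ of degree $n$ in $y$ which is neither linear nor of Riccati type has at most $c\,n$. Both orders of growth are sharp.

The two results follow from one inequality for invariant curves on foliated surfaces. Its proof applies the logarithmic Miyaoka--Yau inequality on a birational model whose numerical invariants are bounded linearly by an adjoint volume.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Consider a differential equation
\begin{equation}\label{e1}
Q(x,y)\,\dot y=P(x,y),
\end{equation}
where $P,Q\in\C[x,y]$ are coprime and $\dot y=dy/dx$. It defines a foliation $\cF$ of $\PP^2$ of degree $d\le\max(\deg P,\deg Q)$, and its algebraic solutions are invariant curves of $\cF$. How large can their degree be, and how many of them can there be?

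The first question goes back to Poincar\'e \cite{Po}. The degree of an invariant curve is at most $d+2$ if the curve is nodal \cite{CL} or contains no dicritical singularity \cite{Ca}. In general there is no bound in terms of $d$, and since Painlev\'e one also prescribes the genus of the curve. Some equations must be excluded even then, see \cite{ChL,LN}. For instance, if $H_n$ is the $n$-th Hermite polynomial, the quadratic Riccati equation
\begin{equation}\label{hermite}
\dot y=-2n+2xy-y^2
\end{equation}
has the invariant rational curve $H_n(x)y-\dot H_n(x)=0$, of degree $n+1$.

The natural hypothesis, introduced in this problem by Pereira \cite{Pe}, is that $\cF$ be \emph{of general type}. This means that its canonical bundle $\KF$ is big after reduction of singularities. The other foliations were classified by Brunella, McQuillan and Mendes, see \cite{Br,Mc}. Up to birational maps they are Riccati, turbulent or Hilbert modular foliations, rational, elliptic or isotrivial fibrations, or finite quotients of foliations generated by holomorphic vector fields.

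The bounds in \cite{Pe} depend on the plurigenera of $\cF$, besides $d$ and the genus. For the \emph{general leaf of a foliation with a rational first integral}, Pereira and Svaldi \cite{PS} removed this dependence, Spicer and Svaldi \cite{SS} obtained a bound linear in the genus, and Vassiliadis \cite{Va} gave explicit constants. After resolving the pencil, such a leaf has self-intersection zero and meets no singular point. Neither property is available for an isolated algebraic solution. Xie and Zhao \cite{XZ} recently bounded arbitrary invariant curves using results of Lu and Miyaoka \cite{LM}, but they require the ambient surface to be of general type. For plane foliations of general type with finitely many algebraic solutions we know of no earlier bound in terms of $d$ and the genus alone. Our first result gives one, with the optimal order of growth.

If $C$ is a reduced curve whose irreducible components have geometric genera $g_1,\dots,g_r$, we put
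\[
\gamma(C)=\sum_{i=1}^r\max(g_i-1,0).
\]

\begin{theorem}\label{t1}
There is an absolute constant $c$ such that every reduced curve $C$ invariant by a foliation of $\PP^2$ of general type and degree $d$ satisfies
\[
\deg C\le c\,(d-1)\bigl(1+\gamma(C)\bigr).
\]
In particular, an irreducible invariant curve of genus $g$ has degree at most $c\,(d-1)\max(g,1)$, and the degrees of all the rational and elliptic invariant curves add up to at most $c\,(d-1)$.

Moreover, for all positive integers $d\equiv2\pmod 4$ and $g\equiv0\pmod 3$ there is a foliation of general type and degree $d$ with an irreducible invariant curve of genus $g$ and degree $(d+2)(2g+1)/4$.
\end{theorem}

We turn to the second question. Gin\'e, Grau and Llibre \cite{GGL} proved that \eqref{e1} has at most $\deg_yP$ polynomial solutions when $Q=1$ and $\deg_yP\ge1$. Gasull, Torregrosa and Zhang \cite{GTZ}, whose paper was our starting point, related the counting problem to the question of Poincar\'e and solved it for Riccati equations. They showed that
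\[
a(x)\dot y=b_0(x)+b_1(x)y+b_2(x)y^2,\qquad b_2\not\equiv0,
\]
with coefficients of degree at most $\eta\ge1$, has at most $\eta+1$ polynomial solutions, and that this number is attained. Bernoulli, Abel and generalized Abel equations are treated in \cite{BCFO,CO,CGM}, see also \cite[Section 6]{Gu}. For an arbitrary first order algebraic equation
\begin{equation}\label{e2}
F(x,y,\dot y)=0,
\end{equation}
Eremenko \cite{Er} proved that the degrees of the rational solutions are bounded by a constant depending on the equation.

Our second result bounds the number of rational solutions of \eqref{e2}, when it is finite, independently of the degree in $x$. We state it over any finite extension $\K$ of $\C(x)$, and we omit $x$ from the notation. Rational solutions correspond to $\K=\C(x)$, which has genus zero.

\begin{theorem}\label{t2}
There is an absolute constant $c$ such that the following statements hold for every finite extension $\K$ of $\C(x)$ of genus $g$.
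\begin{itemize}
\item[$(i)$] If $F\in\K[y,z]$ has total degree $n\ge1$, then $F(y,\dot y)=0$ has either infinitely many solutions in $\K$ or at most $c\,n^2(g+1)$.
\item[$(ii)$] If $P,Q\in\K[y]$ are coprime, of degree at most $n$, $Q\ne0$, and $P/Q$ is not a polynomial in $y$ of degree at most two, then $Q(y)\dot y=P(y)$ has at most $c\,n(g+1)$ solutions in $\K$.
\end{itemize}
Moreover, for $\K=\C(x)$ and each $n\ge4$ there are equations as in $(i)$ and $(ii)$ with finitely many rational solutions and with at least $n(n+3)/2$ and $n$ polynomial solutions, respectively.
\end{theorem}

Therefore, among the nonlinear equations \eqref{e1}, the growth with $\eta$ found in \cite{GTZ} occurs only for Riccati equations. The change $x=\tan(\theta/2)$ gives the same conclusion for trigonometric polynomial coefficients and solutions.

To state the inequality behind both theorems we need a result of Spicer and Svaldi \cite[Theorem 1.4]{SS}, which we use in the following form.

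\smallskip
\noindent(SS) \emph{There are integers $m\ge2$ and $M\ge1$ such that, if $\cF$ is a foliation with reduced singularities on a smooth projective surface $X$ and $\KF$ is big, then $|M(K_X+m\KF)|$ defines a birational map.}
\smallskip

We fix $m$ and $M$ throughout. On any smooth foliated surface $S$ we write
\[
J_S=K_S+m\KF.
\]
For $\cF$ of general type, $v=v(\cF)>0$ denotes the volume of $J_X$ on a model $X$ with reduced singularities. It does not depend on $X$.

\begin{theorem}\label{t3}
There is an absolute constant $c_0$ with the following property. Let $\cF$ be a foliation of general type, with arbitrary singularities, on a smooth complex projective surface $S$. Then for every nef divisor $H$ and every reduced invariant curve $C$ on $S$,
\[
H\cdot C\le c_0\,(H\cdot J_S)\Bigl(1+\frac{\gamma(C)}{v(\cF)}\Bigr).
\]
Moreover, $v(\cF)\ge M^{-2}$.
\end{theorem}

Theorem~\ref{t1} is the case where $H$ is a line. In Theorem~\ref{t2}, $H$ is a fibre $x=\text{constant}$, and this is why the degree in $x$ disappears.

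The proof has to overcome two difficulties. First, neither $d$ nor $v$ bounds the number of blow-ups in the reduction of singularities. We therefore stop the reduction early, and we show that this can be done on a model whose Chern numbers and number of singular points are $O(v)$. The singularities that we keep are $\varepsilon$-canonical in the sense of \cite{PS}. Second, an invariant curve can have arbitrarily many branches at the remaining dicritical points. We show that the gain they produce in the logarithmic Miyaoka--Yau inequality pays for their contribution to $J\cdot C$. The use of that inequality to control singular curves goes back to Hirzebruch \cite{Hi} and Miyaoka \cite{Mi}.

Our constants can be computed from $m$ and $M$. The explicit values of the latter given in \cite{Va} are enormous, and we do not address the best value of $c$. Theorems~\ref{t3} and \ref{t1} are proved in Section~\ref{s2}, and Theorem~\ref{t2} in Section~\ref{s3}.

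\section{Foliations of general type}\label{s2}

After recalling some known results, we prove Theorem~\ref{t3} in three steps: the construction of a model (Proposition~\ref{model}), the estimate of invariant curves on it (Proposition~\ref{curves}), and an application of the Hodge index theorem. The examples of Theorem~\ref{t1} close the section.

All surfaces are smooth, complex and projective, and $e(\cdot)$ is the topological Euler characteristic. We denote by $\cF$ the foliation induced on any birational model. We write $D_1\preceq D_2$ if $D_2-D_1$ is pseudoeffective, which implies $\vol(D_1)\le\vol(D_2)$. The notation $a\ll b$ means that $a$ is at most a positive absolute constant times $b$, and $a=O(b)$ means $|a|\ll b$.

The following facts about foliations can be found in \cite{Br}. A singular point is \emph{elementary} if the linear part of a local generating vector field has a nonzero eigenvalue. It is \emph{resonant of weight $p+q$} if the ratio of the eigenvalues is $p/q$, with $p,q$ coprime positive integers. It is \emph{reduced} if it is elementary and not resonant. A model is reduced if all its singular points are.

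\smallskip
\noindent(F1) The sum of the Milnor numbers of $\cF$ on a surface $X$ is
\[
\mu(X)=e(X)+\KF\cdot(\KF-K_X).
\]

\noindent(F2) Under the blow-up $\sigma$ of a point, $\KF$ becomes $\sigma^*\KF-\ell E$. Here $\ell=-1$ at a regular point, $\ell=0$ at a singular point with non-scalar linear part, $\ell=1$ if the linear part is a nonzero scalar, and $\ell\ge1$ if it is zero. Hence $\mu$ increases by $1-\ell(\ell+1)$, and $J$ becomes $\sigma^*J+(1-m\ell)E$. In particular $v$ is the same on all reduced models.

\smallskip
\noindent(F3) If $\Gamma$ is an irreducible invariant curve of geometric genus $g$, then $\KF\cdot\Gamma$ equals $2g-2$ plus the sum of the vanishing orders of the local generators of $\cF$ lifted to the normalization of $\Gamma$. A branch at a point with invertible linear part has order one. A reduced point has at most two separatrices. At a saddle-node, one has order one and the other, if it exists, has order equal to the Milnor number. If $\Gamma$ contains no singular point of $\cF$, then it is smooth and $\Gamma^2=0$.

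\smallskip
\noindent(F4) By the Poincar\'e--Dulac theorem, at a resonant point $\cF$ is generated in suitable analytic coordinates by
\[
p\,s\,\partial_s+q\,t\,\partial_t,\qquad\text{or by}\qquad s\,\partial_s+(qt+s^q)\,\partial_t\quad(p=1).
\]
The point is reduced by at most $p+q-1$ blow-ups, following Euclid's algorithm. In the second case all of them have $\ell=0$, and the only separatrix is $s=0$. In the linear case the last one has $\ell=1$, the others have $\ell=0$, and the last exceptional curve has coefficient $p+q-1$ in the relative canonical divisor. The separatrices are then the two axes and the branches $t^p=\lambda s^q$, $\lambda\ne0$. Each of these last branches passes through all the centres, with multiplicities $n_j\ge1$ independent of $\lambda$ and such that $\sum n_j=p+q-1$. Its strict transform contains no singular point of the reduced foliation.

\smallskip
Besides (SS), we use three theorems.

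\smallskip
\noindent(T1) (McQuillan, see \cite[Chapter 8]{Br}.) A foliation of general type has a reduced model, namely any relatively minimal one, on which the negative part of the Zariski decomposition of $\KF$ has all its coefficients smaller than one.

\smallskip
\noindent(T2) (Kawamata--Viehweg vanishing on surfaces, see \cite[Theorem 5.1]{Sa}.) If $R$ is a nef and big $\Q$-divisor on $X$, then $H^i(X,K_X+\lceil R\rceil)=0$ for $i>0$. No normal crossing hypothesis is needed.

\smallskip
\noindent(T3) (Logarithmic Miyaoka--Yau inequality, see \cite{Mi,La}.) If $D$ is a reduced divisor with simple normal crossings on $X$ and some positive multiple of $K_X+D$ is effective, then $(K_X+D)^2\le3\,e(X\setminus D)$.

\smallskip
Until the end of the proof of Theorem~\ref{t3}, $\cF$ is of general type. The first lemma provides an integral nef divisor whose intersection numbers are all controlled by $v$.

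\begin{lemma}\label{polar}
We have $v\ge M^{-2}$. On a model $X$ as in {\rm(T1)} there is a nef divisor $A$ such that $|A|$ defines a birational map, $A^2\ge v/12$, and the four numbers
\[
A^2,\qquad \KF\cdot A,\qquad K_X\cdot A,\qquad \chi(\cO_X)
\]
are $O(v)$.
\end{lemma}

\begin{proof}
Write $K=K_X$ and $J=J_X$. Since $\KF$ is big, $K\preceq K+\KF\preceq J$.

Suppose that $|D|$ defines a birational map. Then its moving part $D'$ is nef and $D'^2\ge1$. A nondegenerate surface in $\PP^r$ has degree at least $r-1$, so
\begin{equation}\label{h0a}
h^0(D)\le D'^2+2\le\vol(D)+2.
\end{equation}
By (SS), the moving part $A_0$ of $|MJ|$ satisfies $1\le A_0^2\le M^2v$. This proves the first assertion, and shows that absolute constants are $O(v)$. Applying \eqref{h0a} to $D+A_0$ when $D$ is effective, we get for every divisor $D$ and every $b\ge0$
\begin{equation}\label{h0b}
D\preceq bJ\quad\Longrightarrow\quad h^0(D)\le(b+M)^2v+2.
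\end{equation}

We also need a lower bound. For an effective nef and big divisor $B$, put $\delta(B)=B\cdot(B+K)/2=-\chi(\cO_B)$. As $H^1(X,-B)=0$, we have $h^0(\cO_B)=1$, and so $\delta(B)\ge-1$. If $R$ is a nef and big $\Q$-divisor, then (T2) and the Riemann--Roch theorem give
\begin{equation}\label{h0c}
h^0(K+\lceil R\rceil+B)=h^0(K+\lceil R\rceil)+\lceil R\rceil\cdot B+\delta(B)\ge\lceil R\rceil\cdot B+\delta(B).
\end{equation}

Now we construct $A$ so that $A^2\ge v/12$ and $A\preceq(2M+3)J$.

\smallskip
\noindent$\bullet$ [\emph{Case $v\le12$}]: We take $A=A_0$.

\smallskip
\noindent$\bullet$ [\emph{Case $v>12$}]: Let $J=L+Z$ be the Zariski decomposition. Then $L^2=v$ and $L\le\lceil L\rceil\le J$. Put $j=\lceil v/(2L\cdot A_0)\rceil$. The class $L-(j-1)A_0$ has positive square and positive intersection with $L$, so it is big. Hence $jA_0\preceq(M+1)J$. By \eqref{h0c},
\[
h^0(K+\lceil L\rceil+jA_0)\ge jL\cdot A_0-1\ge v/2-1>0.
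\]
Thus $D=K+\lceil L\rceil+(j+1)A_0$ defines a birational map, $h^0(D)\ge v/2-1$, and $D\preceq(2M+3)J$. We take for $A$ the moving part of $|D|$. By \eqref{h0a}, $A^2\ge v/2-3\ge v/4$.

\smallskip
In both cases $A^2\le(2M+3)^2v$. Let $R$ be the positive part of $\KF$. By (T1), $\lceil R\rceil=\KF$, so \eqref{h0c} and \eqref{h0b} give
\[
\KF\cdot A+\delta(A)\le h^0(K+\KF+A)\ll v.
\]
Since $\KF\cdot A\ge0$ and $\delta(A)\ge-1$, both numbers are $O(v)$. So is $K\cdot A=2\delta(A)-A^2$. Finally, $\chi(\cO_X)=h^0(K+A)-\delta(A)=O(v)$ by (T2) and \eqref{h0b}.
\end{proof}

The next lemma is a quantitative form of the classical reduction to elementary singularities.

\begin{lemma}\label{partial}
Let $\cF$ be a foliation on a surface $Y$. After at most $(4m+3)\mu(Y)$ blow-ups, every singular point is either reduced or resonant of weight at least $m+2$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the sum of the Milnor numbers of the non-elementary points. We claim that, if $\Psi>0$, then at most three blow-ups make it decrease.

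At a point with zero linear part one blow-up suffices, by (F2). At any other non-elementary point there is a generator
\[
\Bigl(y+\sum_{i+j\ge2}a_{ij}x^iy^j\Bigr)\partial_x+\Bigl(\sum_{i+j\ge2}b_{ij}x^iy^j\Bigr)\partial_y.
\]
After one blow-up, the only singular point on the exceptional curve is the origin of the chart $y=xz$. Up to terms of order three, the generator there is
\begin{equation}\label{nilp}
(xz+a_{20}x^2)\,\partial_x+\bigl(b_{20}x-z^2+(b_{11}-a_{20})xz+b_{30}x^2\bigr)\,\partial_z,
\end{equation}
and the curve $x=0$ is invariant.

\smallskip
\noindent$\bullet$ [\emph{Case $b_{20}=0$}]: The linear part of \eqref{nilp} vanishes, and its tangent cone is
\begin{equation}\label{cone}
x\bigl(-2z^2+(b_{11}-2a_{20})xz+b_{30}x^2\bigr).
\end{equation}
A second blow-up has $\ell=1$, so the two blow-ups together leave $\mu$ unchanged. Each simple factor of \eqref{cone} gives an elementary singular point. Since $x$ is such a factor, $\Psi$ has decreased.

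\smallskip
\noindent$\bullet$ [\emph{Case $b_{20}\ne0$}]: In the coordinates $(z,b_{20}x)$ the new point falls under the previous case, with new coefficients $a_{20}=-1$, $b_{11}=1$ and $b_{20}=b_{30}=0$. Then \eqref{cone} has three simple factors, and two more blow-ups leave only elementary points above it.

\smallskip
This proves the claim. After at most $3\mu(Y)$ blow-ups all the singular points are elementary, and by (F2) there are at most $4\mu(Y)$ of them. By (F4), each resonant point of weight at most $m+1$ is then reduced by at most $m$ blow-ups.
\end{proof}

\begin{proposition}\label{model}
The foliation $\cF$ has a model $W$ with the following properties.
\begin{itemize}
\item[$(i)$] Every singular point is reduced or resonant of weight at least $m+2$.
\item[$(ii)$] The numbers $K_W^2$, $\chi(\cO_W)$, $e(W)$, $\mu(W)$ and $h^0(-K_W)$ are $O(v)$.
\item[$(iii)$] Let $\widetilde W\to W$ be the reduction described in {\rm(F4)}, and let $\sigma\colon X'\to W$ be a birational morphism which factors through it. Then $J_{X'}\ge\sigma^*J_W+\Exc(\sigma)$, where $\Exc(\sigma)$ is the reduced exceptional divisor. In particular $\vol(J_W)=v$.
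\end{itemize}
\end{proposition}

\begin{proof}
Take $X$ and $A$ from Lemma~\ref{polar}. Contract $(-1)$-curves of $A$-degree zero, one after another, until none is left, and call $Y$ the resulting surface. The divisor $A$ is the pull-back of a nef and big divisor on $Y$, which we still denote by $A$. The four numbers of Lemma~\ref{polar} are the same on $X$ and on $Y$.

A $K_Y$-negative extremal ray is generated by a $(-1)$-curve, a fibre of a ruling, or a line of $\PP^2$. Each of them has $A$-degree at least one and $K_Y$-degree at least $-3$. By the cone theorem, $K_Y+3A$ is nef. From $(K_Y+3A)^2\ge0$ and the Hodge index theorem we get
\[
-6K_Y\cdot A-9A^2\le K_Y^2\le\frac{(K_Y\cdot A)^2}{A^2}.
\]
Since $A^2\ge v/12$, it follows that $K_Y^2=O(v)$, and then $e(Y)=12\chi(\cO_Y)-K_Y^2=O(v)$. By (F1) and the Hodge index theorem again,
\[
\mu(Y)=e(Y)-\frac{K_Y^2}4+\Bigl(\KF-\frac{K_Y}2\Bigr)^2
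\le e(Y)-\frac{K_Y^2}4+\frac{\bigl((\KF-K_Y/2)\cdot A\bigr)^2}{A^2}\ll v.
\]
If $-K_Y$ is effective, then $|A-K_Y|$ defines a birational map and $A-K_Y\preceq4A$. So \eqref{h0a} gives $h^0(-K_Y)\le16A^2+2\ll v$.

Let $W\to Y$ be given by Lemma~\ref{partial}. It consists of $O(v)$ blow-ups. Each of them changes $K^2$ and $e$ by one, preserves $\chi(\cO)$, increases $\mu$ by at most one, and does not increase $h^0(-K)$. This proves $(i)$ and $(ii)$.

By (F4), the last exceptional curve over a linearizable resonant point has coefficient $p+q-1-m\ge1$ in the difference between $J_{\widetilde W}$ and the pull-back of $J_W$. Every other exceptional curve has the same coefficient as in the relative canonical divisor, hence at least one. This is $(iii)$ for $X'=\widetilde W$. Further blow-ups have $\ell\le0$, so by (F2) they preserve the inequality. Finally, adding an effective exceptional divisor to $\sigma^*J_W$ does not change its volume.
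\end{proof}

The following estimate is the core of the proof. Its division into two cases follows the pattern of work on bounded negativity, see \cite{Ha}.

\begin{proposition}\label{curves}
Every reduced invariant curve $C$ on $W$ satisfies
\[
J_W\cdot C\le(2m+4)\gamma(C)+O(v),\qquad -C^2\le4\gamma(C)+O(v).
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of singular points of $\cF$ on $C$. It contains the singular points of $C$. Let $k_P$ be the number of branches of $C$ at $P$, let $g_i$ be the geometric genera of the components of $C$, and put
\[
s=\#\Sigma\le\mu(W),\qquad k=\sum_{P\in\Sigma}k_P,\qquad \theta=\sum_i(g_i-1).
\]
Every rational component meets $\Sigma$. Otherwise, by (F3), it would be a nef curve of $\KF$-degree $-2$, while $\KF$ is big. Therefore
\begin{equation}\label{theta}
-k\le\theta\le\gamma(C).
\end{equation}
We will prove that
\begin{equation}\label{key}
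K_W\cdot C+mk\le4\gamma(C)+O(v).
\end{equation}
Both assertions follow from it. Indeed, (F3) gives $\KF\cdot C\le2\theta+k+\mu(W)$, which yields the first one. By adjunction $C\cdot(K_W+C)\ge2\theta\ge-2k$, so $-C^2\le K_W\cdot C+2k$. This yields the second one because $m\ge2$.

To prove \eqref{key}, blow up singular points of the reduced total transform of $C$ until it becomes a divisor $D$ with simple normal crossings on a surface $V$. Let $r_j\ge2$ be the multiplicity of the reduced total transform at the $j$-th centre. That blow-up replaces the log canonical divisor by its pull-back minus $(r_j-2)E_j$, so
\begin{equation}\label{f1}
K_V\cdot(K_V+D)=K_W^2+K_W\cdot C+\sum_j(r_j-2).
\end{equation}
Over a point $P$ which has been blown up lies a tree of rational curves, met by the strict transform of $C$ in $k_P$ points. Also $V\setminus D\cong W\setminus C$. Hence
\begin{equation}\label{f2}
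D\cdot(K_V+D)=2\theta+2(k-s),\qquad e(V\setminus D)=e(W)+2\theta+k-s.
\end{equation}

Suppose that $k_P\ge5$. By (F3) and (F4), $P$ is a linearizable resonant point, and at least $k_P-2\ge3$ branches of $C$ at $P$ have the form $t^p=\lambda s^q$ with $\lambda\neq0$. So all the centres in (F4) are blown up in $V$, and at each of them
\[
r_j-2\ge(k_P-2)n_j-2\ge(k_P-4)n_j.
\]
As $\sum n_j=p+q-1\ge m+1$, the centres over $P$ contribute at least $(m+1)(k_P-4)$ to the sum in \eqref{f1}. This is trivially true also when $k_P\le4$. Thus
\begin{equation}\label{gain}
\sum_j(r_j-2)\ge(m+1)(k-4s).
\end{equation}

Next we bound the left-hand side of \eqref{f1} from above.

\smallskip
\noindent$\bullet$ [\emph{Case $h^0(2K_V+D)>0$}]: Then $2(K_V+D)$ is effective, and (T3) and \eqref{f2} give
\[
K_V\cdot(K_V+D)\le3e(W)+4\theta+k-s.
\]

\noindent$\bullet$ [\emph{Case $h^0(2K_V+D)=0$}]: By Serre duality,
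\[
\chi(2K_V+D)\le h^0(-K_V-D)\le h^0(-K_W).
\]
By Riemann--Roch and \eqref{f2}, the left-hand side is $\chi(\cO_W)+K_V\cdot(K_V+D)+\theta+k-s$. Using \eqref{theta} we obtain
\[
K_V\cdot(K_V+D)\le h^0(-K_W)-\chi(\cO_W)+s.
\]

By Proposition~\ref{model}$(ii)$, in both cases $K_V\cdot(K_V+D)\le4\gamma(C)+k+O(v)$. Combining this with \eqref{f1}, \eqref{gain} and $s=O(v)$, we get \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
The bound on $v$ is in Lemma~\ref{polar}. Choose a surface $X'$ with birational morphisms to $S$ and to $\widetilde W$, and let $\sigma\colon X'\to W$ be the induced morphism. Let $C'$ be the strict transform of $C$ on $X'$ and put $C_W=\sigma_*C'$. This is a reduced invariant curve, possibly empty, with $\gamma(C_W)=\gamma(C)$. Set $u=1+\gamma(C)/v$.

Let $J_W=L+Z$ be the Zariski decomposition, so that $L^2=v$. Let $C_0$ be the union of the components of $C_W$ which are not contained in $Z$. The other components have $L$-degree zero, and $Z\cdot C_0\ge0$. Proposition~\ref{curves}, applied to $C_0$ and to $C_W$, gives
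\begin{equation}\label{LC}
0\le L\cdot C_W=L\cdot C_0\le J_W\cdot C_0\ll uv,\qquad -C_W^2\ll uv.
\end{equation}

Pull back $H$, $L$ and $C_W$ to $X'$, keeping their names. Write $H=aL+H^\perp$ and $C_W=bL+C^\perp$, with $H^\perp$ and $C^\perp$ orthogonal to $L$. Then $a=H\cdot L/v\ge0$ and $b=L\cdot C_W/v\ge0$. The intersection form is negative definite on the orthogonal complement of $L$, and $H^2\ge0$. So the Cauchy--Schwarz inequality and \eqref{LC} give
\begin{align*}
H\cdot C_W&\le abv+\sqrt{a^2v-H^2}\,\sqrt{b^2v-C_W^2}\\
&\le(H\cdot L)\Bigl(b+\sqrt{b^2-C_W^2/v}\Bigr)\ll u\,(H\cdot L).
\end{align*}
Since $C'\le C_W+\Exc(\sigma)$ on $X'$, Proposition~\ref{model}$(iii)$ yields
\[
H\cdot C=H\cdot C'\ll u\,H\cdot\bigl(L+\Exc(\sigma)\bigr)\le u\,(H\cdot J_{X'})=u\,(H\cdot J_S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t1}]
If $H$ is a line of $\PP^2$, then $\KF=(d-1)H$ and $H\cdot J_{\PP^2}=m(d-1)-3$. Theorem~\ref{t3} gives the bound with $c=c_0\,mM^2$.
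\end{proof}

\begin{proof}[Examples for Theorem~\ref{t1}]
Let $a=2g/3$, which is a positive even integer. Consider the foliation with first integral
\[
f=x^ay^a(1-x-y)^{a+1}.
\]
It has degree two and seven distinct singular points, so each has Milnor number one. The four affine ones are reduced, because $f$ is holomorphic there. The other three are the points at infinity of the lines $f=0$. Near them $f=s^b/t^{3a+1}$ in suitable coordinates, where $t=0$ is the line at infinity and $b\in\{a,a+1\}$ is coprime to $3a+1$.

Let $E_1,E_2,E_3$ be the last exceptional curves in the reduction of these three points, and let $H$ be the pull-back of the line at infinity. By (F4), $\KF=H-E_1-E_2-E_3$. Each $E_i$ has multiplicity $b\ge a$ in $H$. Hence $(1-1/a)H\preceq\KF$, and the foliation is of general type.

Each $E_i$ is a section of the fibration defined by $f$. So a general fibre $C$ is irreducible, and $\KF\cdot C=(3a+1)-3=2g-2$. By (F3), $C$ has genus $g$. Its degree is $3a+1=2g+1$. This settles the case $d=2$.

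For $d=4k-2$ with $k\ge2$, apply a de Jonqui\`eres transformation of degree $k$. It has one base point of multiplicity $k-1$ and $2k-2$ simple ones, and we choose all of them off $C$ and regular for $\cF$. By (F2), the degree of $\KF$ on the pull-back of a line of the new plane is $k+(3k-3)=d-1$. So the new foliation has degree $d$, and the image of $C$ has degree $k(2g+1)$.
\end{proof}

These examples show that the genus cannot be removed from Theorem~\ref{t1}, even for quadratic equations. Equation \eqref{hermite} shows the same for the hypothesis of general type.

\section{First order algebraic differential equations}\label{s3}

In this section we prove Theorem~\ref{t2}. First we bound the number of invariant sections of a fibred surface, with no assumption on the Kodaira dimension of the foliation (Proposition~\ref{sections} and Lemma~\ref{fuchs}). Then we translate the result to differential equations and give the examples.

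Let $\pi\colon S\to B$ be a morphism with connected fibres onto a smooth curve of genus $g$. Let $\Phi$ be a general fibre and $\nu$ its genus. Let $\cF$ be a foliation on $S$ different from the fibration. The map $T_\cF\to\pi^*T_B$ is nonzero, and its zero divisor $T\ge0$ satisfies
\begin{equation}\label{tang}
\KF=\pi^*K_B+T.
\end{equation}
We put $\tau=T\cdot\Phi=\KF\cdot\Phi\ge0$. In classical terms, $\tau=0$ means that the equation has no movable branch points. The numbers $\nu$ and $\tau$ do not change under blow-ups or under finite base change.

We will use a theorem of Totaro \cite[Theorem 2.1]{To}. If three or more pairwise disjoint connected effective divisors on a smooth projective variety have proportional rational cohomology classes, then they are rational multiples of fibres of a morphism onto a smooth curve.

\begin{proposition}\label{sections}
If $\tau>0$, the number of invariant sections of $\pi$ is $O\bigl((\nu+\tau)(g+1)\bigr)$.
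\end{proposition}

\begin{proof}
If $g\le1$, we pull everything back to a double cover of $B$ of genus two. Distinct invariant sections remain distinct and invariant. So we may assume that $g\ge2$, and also that $S$ is a reduced model. For small $\varepsilon>0$, the effective class $(2g-2)\Phi+\varepsilon T$ has positive square. By \eqref{tang}, $\cF$ is of general type.

Put $t=\Phi\cdot J_S=2\nu-2+m\tau$. Then $0<t\ll\nu+\tau$. Given $N$ invariant sections, we apply Theorem~\ref{t3} to their union with $H=\Phi$, and we get
\[
N\le c_0\,t\Bigl(1+\frac{N(g-1)}v\Bigr).
\]
If $v\ge2c_0t(g-1)$, then $N\le2c_0t$ and we are done. So we assume that $v<2c_0t(g-1)$.

Consider the models $W$ and $\widetilde W$ of Proposition~\ref{model}. Since $B$ is not rational, $\pi$ is a morphism on both, and the $N$ sections persist on them. By (F3) and (F4), each singular point on $W$ has at most two separatrices whose strict transforms contain a singular point of $\cF$ on $\widetilde W$. Hence, after discarding at most
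\[
2\mu(W)\ll v\ll tg
\]
sections, we are left with invariant sections $\Gamma_1,\dots,\Gamma_{N'}$ of $\widetilde W\to B$ which contain no singular point. It suffices to prove that $N'\le2\nu+\tau+2$, and we may assume $N'\ge3$.

The curves $\Gamma_i$ are pairwise disjoint, and $\Gamma_i^2=0$ by (F3). By the Hodge index theorem their classes are proportional. Totaro's theorem gives a morphism $\varphi\colon\widetilde W\to\Delta$ onto a smooth curve such that each $\Gamma_i$ is the support of a fibre. Let $r$ be the degree of $\varphi|_\Phi$. Since $\Gamma_i\cdot\Phi=1$, these fibres are the divisors $r\Gamma_i$.

\smallskip
\noindent$\bullet$ [\emph{Case $r\ge2$}]: The map $\varphi|_\Phi$ is totally ramified at $N'$ points. The Riemann--Hurwitz formula gives $N'(r-1)\le2\nu-2+2r$, so $N'\le2\nu+2$.

\smallskip
\noindent$\bullet$ [\emph{Case $r=1$}]: Now $\varphi|_\Phi$ is an isomorphism, and the fibres of $\varphi$ are transverse to $\Phi$. As $\tau>0$, the foliation $\cF$ is not the fibration $\varphi$. Hence $T_\cF\to\varphi^*T_\Delta$ is nonzero. Its zero divisor contains all the $\Gamma_i$ and has degree $\tau-(2\nu-2)$ on $\Phi$. So $N'\le\tau+2$.
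\end{proof}

The case without movable branch points is classical.

\begin{lemma}\label{fuchs}
If $\tau=0$, then $\pi$ has either infinitely many invariant sections or at most $2\nu+2$.
\end{lemma}

\begin{proof}
The divisor $T$ is contained in fibres. So there is a nonempty Zariski open set $U\subset B$ over which $\pi$ is smooth and $\cF$ is regular and transverse to the fibres. Lifting paths to the leaves gives a monodromy representation of the fundamental group of $U$ in $\operatorname{Aut}(\Phi)$. Distinct invariant sections meet $\Phi$ in distinct fixed points of the monodromy.

Suppose that there are more than $2\nu+2$ invariant sections. A nontrivial automorphism of $\Phi$ has at most $2\nu+2$ fixed points, so the monodromy is trivial. The leaves then define a holomorphic trivialization $U\times\Phi\to\pi^{-1}(U)$. Mark all the fibres with three of the invariant sections. The isomorphisms of marked curves from $\Phi$ to the fibres over $U$ form a scheme finite over $U$. Our trivialization is a holomorphic section of this scheme. Its image is an irreducible component, so the trivialization is algebraic. Hence every leaf over $U$ extends to an invariant section.
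\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{t2}]
Let $B$ be the smooth projective curve with function field $\K$. Recall that, if a rational $1$-form $\omega$ defines $\cF$, then $\KF-K_S$ is the class of the polar divisor of $\omega$ minus its zero divisor.

\smallskip
\noindent$(i)$ The sum of the squares of the degrees of the factors of $F$ is at most $n^2$. So we may assume that $F$ is irreducible over $\K$. If $F_z=\partial F/\partial z$ vanishes identically, there is at most one solution. Otherwise, by B\'ezout's theorem, at most $n^2$ solutions satisfy $F_z(y,\dot y)=0$. We may assume that there is some other solution. It gives a smooth $\K$-point of the curve $F=0$, which is therefore geometrically irreducible.

Let $\pi\colon S\to B$ be a smooth projective model of this curve. Its fibres are connected, and $2\nu-2\le n(n-3)$. Let $\cF$ be defined by
\[
\omega=dy-z\,dx.
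\]
At an affine point with $F_z\ne0$, the function $y$ is a local coordinate on the generic fibre. Hence $\cF$ is not the fibration, and the section defined by such a $\K$-point $(y_0,z_0)$ is invariant if and only if $z_0=\dot y_0$. All but finitely many sections of $\pi$ come from such points.

The functions $y$ and $z$ have degree at most $n$ on $\Phi$. So the polar divisor of $\omega$ has degree at most $2n+n$ on $\Phi$, and
\[
\tau\le2\nu-2+3n\le n^2.
\]
The statement now follows from Proposition~\ref{sections} and Lemma~\ref{fuchs}.

\smallskip
\noindent$(ii)$ Take $S=B\times\PP^1$ and $\omega=Q\,dy-P\,dx$. The solutions give distinct invariant sections. Since $P$ and $Q$ are coprime, the zero divisor of $\omega$ is contained in fibres. The only polar component not contained in a fibre is $y=\infty$, with order $\max(\deg Q+2,\deg P)$. Hence $\nu=0$ and
\[
\tau=\max(\deg Q,\deg P-2).
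\]
By hypothesis $1\le\tau\le n$, and Proposition~\ref{sections} applies.
\end{proof}

\begin{proof}[Examples for Theorem~\ref{t2}]
For $(ii)$ it suffices to take $\dot y=(y-1)(y-2)\cdots(y-n)$.

For $(i)$, put $N=n(n+3)/2$. Since $n\ge4$, there are two non-isomorphic smooth projective plane curves $\Phi_0$ and $\Phi_1$ of degree $n$. The polynomials in $(y,z)$ of degree at most $n$ form a space of dimension $N+1$, and their restrictions to $\Phi_j$ form a space of dimension $N$. So we can choose $N$ affine points $(\alpha_{ij},\beta_{ij})\in\Phi_j$ which impose independent conditions on them. By Hermite interpolation there are polynomials $y_1(x),\dots,y_N(x)$ with
\[
y_i(j)=\alpha_{ij},\qquad \dot y_i(j)=\beta_{ij},\qquad j=0,1.
\]
Let $F(x,y,z)$ be the determinant of the square matrix whose rows are the $N+1$ monomials of degree at most $n$, evaluated at $(y,z)$ and at the $N$ points $(y_i(x),\dot y_i(x))$. Then $y_1,\dots,y_N$ are distinct polynomial solutions of \eqref{e2}.

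For $j=0,1$, the polynomial $F(j,y,z)$ is an equation of $\Phi_j$. Hence $F=0$ defines a smooth non-isotrivial curve of degree $n$ and genus at least three over $\C(x)$. By the Manin--Grauert theorem \cite{Gr}, it has finitely many $\C(x)$-points. So the equation has finitely many rational solutions.
\end{proof}

\end{document}
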